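\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\intr}{\int_{\R^3}}
\newcommand{\mh}{\mathcal H}
\newcommand{\mt}{\mathcal T}
\newcommand{\md}{\mathcal D}
\newcommand{\me}{\mathcal E}
\newcommand{\mn}{\mathcal N}
\newcommand{\mr}{\mathcal R}
\newcommand{\mP}{\mathcal P}
\newcommand{\sM}{\mathsf M}
\newcommand{\sD}{\mathsf D}
\newcommand{\Zin}{Z_{\rm in}}
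\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Local well-posedness for inviscid thick sprays]{Local well-posedness for inviscid thick sprays in Sobolev spaces with exponential weight: a necessary and sufficient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
In a thick spray, droplets and gas interact through the drag force, the volume fraction, and the pressure gradient. We study the model in which the gas obeys the compressible Euler equations and the droplets obey a Vlasov or Boltzmann equation. Its well-posedness in Sobolev spaces was left open by Ertzbischoff and Han-Kwan, who treated a viscous gas. We prove that the Cauchy problem is locally well-posed near a given state, in Sobolev spaces with exponential weight and with Lipschitz dependence in weighted $L^2$, if and only if that state satisfies a Penrose condition. No derivative or weight is lost, the data may be large, and the drag may depend on the gas density. For locally Maxwellian droplets, the condition is an explicit bound on the relative velocity of the two phases.
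\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

A spray is called \emph{thick} when the droplets fill a part of the volume that cannot be neglected. Kinetic--fluid models for this regime go back to Dukowicz \cite{Du} and O'Rourke \cite{OR}, and they are used to simulate fuel injection; see also \cite{BDM,EHK}. With the mass and the volume of a droplet normalized to one, the model for an inviscid gas reads
\begin{equation}\label{main_sys}
\begin{aligned}
&\pa_t f+v\cdot\nabla_x f+\nabla_v\cdot\big((\kappa(u-v)-\nabla_x p)f\big)=Q(f,f),\qquad \alpha=1-\intr f\,dv,\\
&\pa_t(\alpha\rho)+\nabla_x\cdot(\alpha\rho u)=0,\\
&\pa_t(\alpha\rho u)+\nabla_x\cdot(\alpha\rho u\otimes u)+\alpha\nabla_x p=\kappa\intr(v-u)f\,dv,\\
&\pa_t(\alpha\rho\mathfrak e)+\nabla_x\cdot(\alpha\rho\mathfrak e u)+p\big(\pa_t\alpha+\nabla_x\cdot(\alpha u)\big)=\kappa\intr|v-u|^2f\,dv.
\end{aligned}
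\end{equation}
Here $x\in\T^3=(\R/2\pi\mathbb Z)^3$, $v\in\R^3$, and $f(t,x,v)\ge0$ is the distribution of droplets. The gas has volume fraction $\alpha$, velocity $u$, pressure $p$, and specific entropy $s$. Its density $\rho$, internal energy $\mathfrak e$, temperature $\theta$, and the drag coefficient $\kappa$ are given smooth functions of $(p,s)$ on an open set $\mathcal O\subset\R^2$, with
\[
\rho,\theta,\kappa>0,\qquad c^{-2}:=\pa_p\rho>0,\qquad d\mathfrak e=\theta\,ds+p\rho^{-2}\,d\rho .
\]
Both $\kappa=1$ and $\kappa=\rho$ are allowed. The barotropic model is the case where $\rho$ and $\kappa$ depend only on $p$. The last equation then decouples, and $s$ can be dropped from all statements and proofs below. The operator $Q=Q^+-Q^-$ describes collisions of hard spheres:
\[
\intr Q(f,g)\varphi\,dv=\nu\int_{\R^6\times\Sp^2}|(v-v_*)\cdot\omega|\,f(v)g(v_*)\big(\varphi(v')-\varphi(v)\big)\,d\omega dv_*dv,
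\]
where $v'=v-\iota((v-v_*)\cdot\omega)\omega$, and $\nu\ge0$, $\iota\in[\frac12,1]$ are constants. Collisions are absent if $\nu=0$, elastic if $\iota=1$, and inelastic if $\iota<1$.

If $\alpha$ is replaced by $1$ and $\nabla_xp$ is removed from the kinetic equation, the local theory is well developed. Baranger and Desvillettes \cite{BD} treated the Euler--Vlasov system, and Mathiaud \cite{Ma} included collisions. Choi and Jung \cite{CJ22,CJ} handled a density-dependent drag without compact support in velocity, for the Vlasov and BGK equations in a viscous gas.

For thick sprays, well-posedness in Sobolev spaces was conjectured in \cite{BD}. Ertzbischoff and Han-Kwan \cite{EHK} proved it for a \emph{viscous} gas under a Penrose stability condition, and they list the Euler case as an open question \cite[Section 1.2]{EHK}. For the Euler case, Buet, Despr\'es, and Desvillettes \cite{BDD} proved the linear stability of homogeneous, radially decreasing profiles. Fournet \cite{Fo} gave a criterion for linear instability. Bian, Despr\'es, Fournet, and Grenier \cite{BDFG} showed that the droplets damp or amplify sound waves by Landau's mechanism, and that amplification makes the linearized problem ill-posed. Nonlinear Sobolev solutions were constructed in \cite{FBD} for a modified model, in which the pressure gradient and the volume fraction are smoothed by a convolution.

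In this paper we answer the question for the unmodified system \eqref{main_sys}, by determining the states near which it is locally well-posed.

\subsection{Difficulties and comparison with previous works}

An energy estimate for $m$ derivatives of $f$ involves $m+1$ derivatives of $p$. Because of the volume fraction, an estimate for $m$ derivatives of $p$ involves $m+1$ derivatives of the moments of $f$. In \cite{EHK} the velocity $u$ is regularized by viscosity, and the loss is reduced to a scalar equation for the density. That equation is treated by the method of Han-Kwan and Rousset \cite{HKR}, which rests on straightening the characteristics. Without viscosity, the sound waves belong to the principal part of the system. Hence the stability condition is different, and any smoothing of the gas has to come from the droplets.

The second difficulty is the growth in $v$. Sound waves are damped only by droplets whose velocity component in the direction of propagation matches the wave speed. Thus the tail of $f$ matters, and in the presence of collisions it cannot be cut off. On the other hand, both $Q$ and the term $\pa_x\kappa\,v\cdot\nabla_vf$ lose one power of $|v|$. In \cite{EHK}, a density-dependent drag is treated for data with compact support in velocity.

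\subsection{Outline of our strategy}

We start from the idea of Choi and Jung \cite{CJ}. If $f$ is measured with the weight
\[
W(v):=e^{\la v\ra^k},\qquad \la v\ra=(1+|v|^2)^{1/2},\qquad 1<k<2,
\]
then the drag produces the damping term $k\kappa\la v\ra^k$. Since $k>1$, every error that grows like $|v|$ is small on a short time interval. Since $k<2$, local Maxwellians of any temperature are admitted.

We combine this with a variant of the multiplier used by Jabin, Lin, and Tadmor \cite{JLT} to prove averaging lemmas. Our multiplier is truncated so that its commutator with the force term costs one power of $|v|$ and no derivative. The damping absorbs this cost. The result is an energy estimate in which the moments of $f$ gain half a derivative and the force may lose half a derivative (Lemma \ref{L:kin}). Averaging lemmas were used in energy estimates for less singular forces in \cite{Ch,CJe}.

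The multiplier is also nonnegative, and it nearly vanishes on the frequencies generated by free streaming. This lets us replace the kinetic equation by free transport when we compute moments (Lemma \ref{L:comp}). After freezing the coefficients, the Penrose condition gives the missing half derivative of the pressure (Proposition \ref{P:lin}). The necessity of the condition follows from a rescaling argument of Lax--Mizohata type; compare \cite{Ba,HKN} for singular Vlasov equations.

\subsection{Main results}

Throughout, $k\in(1,2)$ and an integer $m\ge7$ are fixed. We write $\nabla=\nabla_x$, $\Delta=\Delta_x$, and $\Lambda=(1-\Delta)^{1/2}$. The symbol $\pa$ denotes a partial derivative in $(x,v)$ of order $|\pa|\ge0$. The norm and the inner product of $L^2$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$, and $L^2_{(\ell)}$ has the norm $\|g\|_{(\ell)}=\|\la v\ra^\ell g\|$. For $Z=(f,U)$ with $U=(p,u,s)$, we set
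\[
\|f\|_{H^j_k}:=\sum_{|\pa|\le j}\|W\pa f\|,\qquad \|Z\|_{\mh^j}:=\|f\|_{H^j_k}+\|U\|_{H^j},\qquad \md(f):=\sum_{|\pa|\le m}\|W\pa f\|_{(k/2)} .
\]
A state $Z\in\mh^m$ is \emph{admissible} if $f\ge0$, $\alpha>0$, and $(p,s)\in\mathcal O$ everywhere.

\begin{definition}\label{D1}
A regular solution on $[0,T]$ is a distributional solution $Z\in C([0,T];\mh^m)$ of \eqref{main_sys} with admissible values and $\md(f)\in L^2(0,T)$. The system is well-posed near an admissible state $Z_0$ if there are $\delta_*,T,M,C>0$ such that:
\begin{enumerate}
\item[(i)] each admissible $\Zin$ with $\|\Zin-Z_0\|_{\mh^m}<\delta_*$ is the initial value of a unique regular solution on $[0,T]$, and $\sup_{t\le T}\|Z(t)\|_{\mh^m}\le M$;
\item[(ii)] any two of these solutions satisfy $\sup_{t\le T}\|Z(t)-Z'(t)\|_{\mh^0}\le C\|Z(0)-Z'(0)\|_{\mh^0}$.
\end{enumerate}
\end{definition}

These are the properties familiar from quasilinear symmetric hyperbolic systems. For an admissible state we put
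\[
a:=\rho c^2,\qquad b:=\rho c^2/\alpha,
\]
and for $x\in\T^3$, $\omega\in\Sp^2$, and $\im z>0$ we define
\begin{equation}\label{penrose}
I(x,\omega,z):=\intr\frac{\omega\cdot\nabla_vf(x,v)}{\omega\cdot(v-u(x))-z}\,dv,\qquad \mP(x,\omega,z):=c(x)^2-z^2+b(x)z^2I(x,\omega,z).
\end{equation}
Both functions extend continuously to $\im z\ge0$ by Lemma \ref{L:I}. The equation $\mP=0$ is the high-frequency dispersion relation of the linear theory; cf. \cite{BDFG,Fo}. Our Penrose condition is
\begin{equation}\tag{P}\label{P}
\mP(x,\omega,z)\ne0\qquad\text{for all } x\in\T^3,\ \omega\in\Sp^2,\ \im z\ge0 .
\end{equation}

\begin{theorem}\label{T1}
If an admissible state $Z_0$ satisfies \eqref{P}, then \eqref{main_sys} is well-posed near $Z_0$. Moreover, the solutions satisfy
\[
p\in L^2(0,T;H^{m+1/2}(\T^3))\qquad\text{and}\qquad \nabla\cdot u\in L^2(0,T;H^{m-1/2}(\T^3)).
\]
\end{theorem}

The converse also holds.

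\begin{theorem}\label{T2}
If \eqref{main_sys} is well-posed near an admissible state $Z_0$, then $Z_0$ satisfies \eqref{P}.
\end{theorem}

For droplets that are isotropic around their mean velocity, the condition can be computed.

\begin{corollary}\label{C1}
Let $Z_0$ be admissible, with $f_0(x,v)=\Psi(x,|v-V(x)|^2)$ and $\Psi>0$. Then \eqref{main_sys} is well-posed near $Z_0$ if and only if
\begin{equation}\label{slip}
|V-u_0|^2\left(\frac1{c_0^2}+\frac{\rho_0}{\alpha_0}\intr\frac{f_0}{|v-V|^2}\,dv\right)<1\qquad\text{on }\T^3 .
\end{equation}
For a local Maxwellian with temperature $T_f(x)$, the integral equals $(1-\alpha_0)/T_f$.
\end{corollary}

\begin{remark}
The volume fraction of the droplets need not be small: \eqref{slip} always holds when $V=u_0$. Conversely, smallness does not imply stability. If $f_0(x,\cdot)=0$ at one point, then $\mP=c^2-z^2$ there and \eqref{P} fails. In the viscous case, all sufficiently small profiles are stable \cite{EHK}.
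\end{remark}

\begin{remark}
The solution stays in the space of the data, whereas $f$ loses one derivative in the viscous theorem of \cite{EHK}. By \eqref{ehrling} below, it depends continuously on the data in $C([0,T];\mh^{m-1})$. We do not address continuous dependence in the top norm.
\end{remark}

\begin{remark}
Theorem \ref{T2} concerns a full neighborhood of $Z_0$, in the sense of Definition \ref{D1}. It does not exclude solutions for particular data that violate \eqref{P}.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:2} collects weighted inequalities and commutator bounds. Section \ref{sec:3} contains the linear estimates. In Section \ref{sec:4} we regularize the system and bound its solutions uniformly. Theorem \ref{T1} is proved in Section \ref{sec:5}, and Theorem \ref{T2} and Corollary \ref{C1} in Section \ref{sec:6}. Two technical proofs are given in the appendices.

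\section{Preliminaries}\label{sec:2}

We first record some properties of the weighted spaces.

\begin{lemma}\label{L:hardy}
We have $\|Wf\|_{H^j_xH^2_v}\le C\|f\|_{H^{j+2}_k}$. The embedding $\mh^m\subset\mh^{m-1}$ is compact, and for every $\gamma>0$,
\begin{equation}\label{ehrling}
\|Z\|_{\mh^{m-1}}\le\gamma\|Z\|_{\mh^m}+C_\gamma\|Z\| .
\end{equation}
Consequently, a family bounded in $L^\infty(0,T;\mh^m)$, with time derivatives bounded in $L^\infty(0,T;L^2)$, is relatively compact in $C([0,T];\mh^{m-1})$. Its modulus of continuity depends only on these two bounds.
\end{lemma}

\begin{proof}
For $\ell\ge0$ we have $\nabla_v\cdot(v\la v\ra^{2\ell+k-2}W^2)\ge2\la v\ra^{2(\ell+k-1)}W^2$. Multiplying by $f^2$ and integrating by parts gives
\[
\|Wf\|_{(\ell+k-1)}\le\|W\nabla_vf\|_{(\ell)}
\]
for $f\in C_c^\infty$, a dense subspace of $H^j_k$. The first claim follows because $|\nabla_v^iW|\le C\la v\ra^{i(k-1)}W$. The same inequality controls the velocity tails of $W\pa f$ for $|\pa|\le m-1$, so Rellich's theorem gives the compactness. The rest follows from Ehrling's lemma and the Arzel\`a--Ascoli theorem.
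\end{proof}

The collision operator commutes with translations in $v$, so it obeys the Leibniz rule. The next bound is a weighted form of the convolution inequalities in \cite{ACG}. It is proved in Appendix \ref{app:A}.

\begin{lemma}\label{L:Q}
With all norms taken in $v$,
\[
\|WQ^\pm(f,g)\|_{(-1/2)}\le C\big(\|Wf\|_{(1/2)}\|Wg\|+\|Wf\|\|Wg\|_{(1/2)}\big),\qquad \|Q^\pm(f,g)\|\le C\|Wf\|\|Wg\| .
\]
\end{lemma}

We will freeze coefficients by means of the following lemma.

\begin{lemma}\label{L:com}
Let $\mathbb H$ be a Hilbert space, $\beta\in H^3(\T^3;\mathbb H)$, and let $h$ be a scalar function on $\T^3$.
\begin{enumerate}
\item[(i)] If $n(\xi)$ is Lipschitz, then $\|[n(D_x),\beta]h\|\le C_n\|\beta\|_{H^3}\|h\|$.
\item[(ii)] Let $A$ be $\pa_{x_j}$ or $|\nabla|$, let $\beta_*\in\mathbb H$, and let $\phi,\tilde\phi\in C^\infty(\T^3)$ satisfy $\tilde\phi\phi=\phi$. Then
\[
\|\phi\beta Ah-\beta_*A(\phi h)\|_{H^{-1/2}}\le\|\tilde\phi(\beta-\beta_*)\|_{L^\infty}\|\phi h\|_{H^{1/2}}+C_{\phi,\tilde\phi}\big(\|\beta\|_{H^3}+|\beta_*|\big)\|h\| .
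\]
In particular, $\|\beta Ah\|_{H^{-1/2}}\le C\|\beta\|_{H^3}\|h\|_{H^{1/2}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), expand $\beta$ in a Fourier series and use $\sum_l|l||\hat\beta(l)|\le C\|\beta\|_{H^3}$. For (ii), put $\beta_1=\tilde\phi(\beta-\beta_*)$ and apply (i) to the commutators in
\begin{align*}
\phi\beta Ah-\beta_*A(\phi h)&=\beta_1A(\phi h)+(\beta_*+\beta_1)[\phi,A]h,\\
\Lambda^{-1/2}\beta_1A&=\beta_1\Lambda^{-1/2}A+[\Lambda^{-1/2}A,\beta_1]+\Lambda^{-1/2}[\beta_1,A].\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{L:I}
For an admissible state, $I$ is holomorphic in $\im z>0$, extends continuously to $\T^3\times\Sp^2\times\{\im z\ge0\}$, and satisfies $|I|\le C\la z\ra^{-1}$. Thus $\mP=-z^2+O(\la z\ra)$ uniformly in $(x,\omega)$.
\end{lemma}

\begin{proof}
Let $\hat f(x,\eta)$ be the Fourier transform in $v$. It is continuous, and $|\hat f|+|\nabla_\eta\hat f|\le C\la\eta\ra^{-5}$ because $m\ge7$. From $(\tau-z)^{-1}=i\int_0^\infty e^{-it(\tau-z)}dt$ we get
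\[
I=-\int_0^\infty e^{itz}\,t\,e^{it\omega\cdot u(x)}\hat f(x,t\omega)\,dt .
\]
The claims follow from dominated convergence and one integration by parts.
\end{proof}

\section{Linear estimates}\label{sec:3}

In this section $0<T\le1$ and $0\le\e\le1$. No constant depends on $T$ or $\e$, and $L^q_T$ stands for $L^q(0,T)$.

\subsection{The kinetic equation}
Let $F=E(t,x)-\kappa(t,x)v$, where $\|(E,\kappa)\|_{L^\infty_TH^3}\le K$ and $\kappa\ge1/K$. Constants may depend on $K$. We set
\[
\mt:=\pa_t-\e\Delta+v\cdot\nabla+F\cdot\nabla_v,\qquad Y:=H^{1/2}_xH^{-2}_v,\qquad Y':=H^{-1/2}_xH^2_v,
\]
\[
\|g\|_X:=\|g\|_{L^\infty_TL^2}+\|g\|_{L^2_TL^2_{(k/2)}}+\|g\|_{L^2_TY}+\sqrt\e\,\|\nabla g\|_{L^2_TL^2}.
\]
Since $k>1$, H\"older's inequality gives $\|g\|_{(1/2)}\le\|g\|^{1-1/k}\|g\|_{(k/2)}^{1/k}$, and hence
\begin{equation}\label{key}
\|g\|_{L^2_TL^2_{(1/2)}}\le T^\vartheta\|g\|_X,\qquad \vartheta:=\frac{k-1}{2k}\in\Big(0,\frac14\Big).
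\end{equation}

Let $(\xi,\eta)$ be the Fourier variables of $(x,v)$, and write $\omega=\xi/|\xi|$. Fix a smooth function $0\le\chi\le1$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. We define
\[
\mu(\xi,\eta):=1+\chi\Big(\frac{\la\eta\ra}{|\xi|}\Big)\frac{\omega\cdot\eta}{\la\eta\ra},\qquad \mu(0,\eta):=1,\qquad \sM:=\mu(D_x,D_v).
\]
The factor $\omega\cdot\eta/\la\eta\ra$ is the multiplier of \cite{JLT}. The operator $\sM$ is self-adjoint, preserves real functions, and satisfies $0\le\sM\le2$.

\begin{lemma}\label{L:M}
The operator $\sM$ is bounded on $L^2_{(\ell)}$ for $|\ell|\le1$. For smooth, rapidly decaying $g$,
\begin{align}
2\la v\cdot\nabla g,\sM g\ra&\ge\|g\|_Y^2-C\|g\|^2,\label{M1}\\
\|[\sM,F\cdot\nabla_v]g\|_{(-1/2)}&\le C\|g\|_{(1/2)}.\label{M2}
\end{align}
Moreover,
\begin{equation}\label{M3}
\la\eta\ra\,\mu(\xi,\eta)\le4\la\eta+\tau\xi\ra\qquad\text{for all }\tau\in[0,1].
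\end{equation}
\end{lemma}

\begin{proof}
On the support of $\mu-1$ we have $|\xi|\ge\la\eta\ra/3$. Thus $\mu$ is smooth on $\R^6$ and $|\nabla_{\xi,\eta}^j\mu|\le C_j\la\eta\ra^{-j}$. Multiplication by a function in $W^{1,\infty}(\R^3_\eta)$ is bounded on $H^\ell(\R^3_\eta)$ for $|\ell|\le1$. Hence a Fourier multiplier with symbol $n$ has norm at most $C\sup(|n|+|\nabla_\eta n|)$ on $L^2_{(\ell)}$. This applies to $\sM$.

The operator $v\cdot\nabla$ becomes $-\xi\cdot\nabla_\eta$ in Fourier variables. So the left side of \eqref{M1} is the quadratic form with symbol
\[
\xi\cdot\nabla_\eta\mu=\chi\,|\xi|\,\frac{\la\eta\ra^2-(\omega\cdot\eta)^2}{\la\eta\ra^3}+\chi'\,\frac{(\omega\cdot\eta)^2}{\la\eta\ra^2}\ge\frac{\la\xi\ra}{\la\eta\ra^4}-C .
\]
Here we used that $|\xi|\le\la\eta\ra$ wherever $\chi\ne1$.

For a function $\beta(x)$ we have
\[
[\sM,\beta\pa_{v_j}]=\sum_{l\in\mathbb Z^3}\hat\beta(l)e^{il\cdot x}n_l(D_x,D_v),\qquad n_l=i\eta_j\big(\mu(\xi+l,\eta)-\mu(\xi,\eta)\big),
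\]
and $|n_l|+|\nabla_\eta n_l|\le C|l|$. This commutator therefore has norm at most $C\|\beta\|_{H^3}$ on $L^2_{(1/2)}$. This handles $E\cdot\nabla_v$. For the drag, write
\[
[\sM,v_j\kappa\pa_{v_j}]g=v_j[\sM,\kappa\pa_{v_j}]g+[\sM,v_j]\pa_{v_j}(\kappa g),
\]
and note that $[\sM,v_j]\pa_{v_j}$ has the bounded symbol $\eta_j\pa_{\eta_j}\mu$. This proves \eqref{M2}.

Finally, let $\zeta=\eta+\tau\xi$, so that $\la\eta\ra\le\la\zeta\ra+\tau|\xi|$. If $\la\eta\ra\le2|\xi|$, then
\[
\la\eta\ra\mu=\la\eta\ra+\omega\cdot\zeta-\tau|\xi|\le2\la\zeta\ra .
\]
Otherwise $\la\eta\ra\le\la\zeta\ra+\la\eta\ra/2$, and \eqref{M3} follows from $\mu\le2$.
\end{proof}

\begin{lemma}\label{L:av}
Let $\ell\in[\frac12,1]$. Suppose that $g\in L^2_TL^2_{(\ell)}$ solves $\mt g=S+r$, with $g(0)\in L^2$, $S\in L^2_TY'$, and $r\in L^2_TL^2_{(-\ell)}$. Then
\begin{equation}\label{av}
\|g\|_{L^2_TY}^2\le C\Big(\|g(0)\|^2+\|S\|_{L^2_TY'}^2+\|g\|_{L^2_TL^2_{(1/2)}}^2+\int_0^T|\la\sM r,g\ra|\,dt\Big).
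\end{equation}
\end{lemma}

\begin{proof}
We multiply $g$ by $\chi(|v|/R)$ and then mollify in $(x,v)$. The function $F\cdot\nabla_v\chi(|v|/R)$ is uniformly bounded and tends to zero pointwise. For fixed $R$, the mollification error tends to zero in $L^2_TL^2$ by Friedrichs' lemma. We thus obtain approximations of $(g,g(0),S,r)$, converging in the spaces of the statement, for which $g$ is smooth in $(x,v)$ and compactly supported. It suffices to treat these.

Since $\nabla_v\cdot F=-3\kappa$,
\[
2\la F\cdot\nabla_vg,\sM g\ra=\la[\sM,F\cdot\nabla_v]g,g\ra+3\la\kappa g,\sM g\ra .
\]
We test the equation with $2\sM g$. By \eqref{M1}, \eqref{M2}, and $\sM\ge0$,
\[
\frac d{dt}\la\sM g,g\ra+\|g\|_Y^2\le C\|g\|_{(1/2)}^2+4\|S\|_{Y'}\|g\|_Y+2|\la\sM r,g\ra| .
\]
Integration in time and Young's inequality give \eqref{av}.
\end{proof}

We now add the damping created by the weight.

\begin{lemma}\label{L:kin}
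Suppose that $g\in L^2_TL^2_{(k/2)}$ solves $\mt g+k\kappa\la v\ra^kg=S+r$. Then
\begin{equation}\label{kin}
\|g\|_X\le C\Big(\|g(0)\|+\|S\|_{L^2_TY'}+T^\vartheta\|r\|_{L^2_TL^2_{(-1/2)}}\Big),
\end{equation}
and $g\in C([0,T];L^2)$ if the right side is finite.
\end{lemma}

\begin{proof}
First let $g$ be smooth in $(x,v)$ and compactly supported. Put
\[
B:=\|g(0)\|^2+\big(\|S\|_{L^2_TY'}+T^\vartheta\|r\|_{L^2_TL^2_{(-1/2)}}\big)\|g\|_X .
\]
We test the equation with $g$ and use $\la F\cdot\nabla_vg,g\ra\ge0$ and \eqref{key}. This gives
\[
\|g\|_{L^\infty_TL^2}^2+\|g\|_{L^2_TL^2_{(k/2)}}^2+\e\|\nabla g\|_{L^2_TL^2}^2\le CB .
\]
Next we apply \eqref{av} with $r-k\kappa\la v\ra^kg$ in place of $r$. Since $|\la\sM(\kappa\la v\ra^kg),g\ra|\le C\|g\|_{(k/2)}^2$, we get $\|g\|^2_{L^2_TY}\le CB+C\|S\|_{L^2_TY'}^2$. Adding the two bounds proves \eqref{kin}. In general we use the approximations from the previous proof. By \eqref{kin}, they form a Cauchy sequence in $X\cap C([0,T];L^2)$.
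\end{proof}

For $G\in H^2(\R^3;\R^3)$ and $q\in L^2_TH^{1/2}$, let $h=h[G,q]$ solve the free transport problem
\[
(\pa_t-\e\Delta+v\cdot\nabla)h=G(v)\cdot\nabla q,\qquad h(0)=0 .
\]
The next lemma shows that, for a short time, the force $F$ has little effect on velocity averages.

\begin{lemma}\label{L:comp}
We have
\begin{equation}\label{free}
\|h\|_{L^2_TY}\le C\|G\|_{H^2}\|q\|_{L^2_TH^{1/2}}.
\end{equation}
If $g\in X$ solves $\mt g=G\cdot\nabla q+S+r$, then for every $\gamma>0$,
\begin{equation}\label{comp}
\begin{aligned}
\|g-h\|_{L^2_TY}&\le C\big(\|g(0)\|+\|S\|_{L^2_TY'}\big)+\gamma\|q\|_{L^2_TH^{1/2}}\\
&\quad+C_{\gamma,G}T^{\vartheta/2}\Big(\|g\|_X+\|q\|_{L^2_TH^{1/2}}+\|r\|_{L^2_TL^2_{(-1/2)}}\Big),
\end{aligned}
\end{equation}
where $C$ is independent of $G$ and $\gamma$.
\end{lemma}

\begin{proof}
Duhamel's formula reads
\begin{equation}\label{duh}
\hat h(t,\xi,\eta)=\int_0^te^{-\e|\xi|^2\tau}\,i\xi\cdot\hat G(\eta+\tau\xi)\,\hat q(t-\tau,\xi)\,d\tau .
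\end{equation}
By Young's inequality in time and the Cauchy--Schwarz inequality,
\[
\|\hat h(\cdot,\xi,\eta)\|_{L^2_T}^2\le\|\hat q(\cdot,\xi)\|_{L^2_T}^2\Big(\int_\R|\hat G(\eta+\tau\omega)|\,d\tau\Big)^2\le\pi\|\hat q(\cdot,\xi)\|_{L^2_T}^2\int_\R\la\eta+\tau\omega\ra^2|\hat G(\eta+\tau\omega)|^2d\tau .
\]
The last integral depends only on the part of $\eta$ orthogonal to $\omega$. We multiply by $\la\xi\ra\la\eta\ra^{-4}\le\la\xi\ra\la\eta\cdot\omega\ra^{-4}$, integrate in $\eta$, and sum in $\xi$. This gives \eqref{free}.

To prove \eqref{comp}, we may assume that $G\in C_c^\infty$. Indeed, replacing $G$ by $G'$ changes both $S$ in $L^2_TY'$ and $h$ in $L^2_TY$ by at most $C\|G-G'\|_{H^2}\|q\|_{L^2_TH^{1/2}}$. This accounts for the term with $\gamma$. In the same way, by a passage to the limit, we may assume that $q$ is smooth. Then $h$ is smooth and its velocity support lies in that of $G$.

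By \eqref{duh}, \eqref{M3}, and the boundedness of $\nabla_\eta(\eta\mu)$,
\[
|\hat h|+|\eta\mu\hat h|+|\nabla_\eta(\eta\mu\hat h)|\le C_G\int_0^t\frac{|\xi|\,|\hat q(t-\tau,\xi)|}{\la\eta+\tau\xi\ra^4}\,d\tau\le C_G\Big(\int_0^t\frac{|\xi|\,|\hat q(t-\tau,\xi)|^2}{\la\eta+\tau\xi\ra^4}\,d\tau\Big)^{1/2}.
\]
Taking the $L^2$ norm in $(\xi,\eta)$, we find
\[
\|h(t)\|_{(1)}+\|\nabla_v\sM h(t)\|_{(1)}\le C_G\|q\|_{L^2_TH^{1/2}} .
\]
Since $\sM(F\cdot\nabla_vh)=F\cdot\nabla_v\sM h+[\sM,F\cdot\nabla_v]h$, it follows from \eqref{M2} that
\[
\|\sM(F\cdot\nabla_vh)\|_{L^\infty_TL^2_{(-1/2)}}\le C_G\|q\|_{L^2_TH^{1/2}} .
\]
Now $\mt(g-h)=S+(r-F\cdot\nabla_vh)$, and \eqref{key} gives
\[
\|g-h\|_{L^2_TL^2_{(1/2)}}\le C_GT^\vartheta\big(\|g\|_X+\|q\|_{L^2_TH^{1/2}}\big).
\]
Inserting the last two bounds into \eqref{av}, applied to $g-h$, proves \eqref{comp}.
\end{proof}

\subsection{The coupled system}
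From here to the end of Section \ref{sec:5}, $Z_0$ is an admissible state satisfying \eqref{P}, and constants may depend on $Z_0$. We fix $\delta_0\in(0,1]$ such that $(p,s,\alpha)$ stays in a compact subset of $\mathcal O\times(0,\infty)$ on the ball
\[
\mathfrak B:=\{Z:\|Z-Z_0\|_{\mh^6}\le3\delta_0\}.
\]
For $Z\in\mathfrak B$, the force $F=\kappa(u-v)-\nabla p$ has the form considered above, with $E=\kappa u-\nabla p$ and a fixed $K$. By Lemma \ref{L:hardy}, $W\nabla_vf$ is bounded in $H^3_xH^2_v$. We put
\[
\sD_\e:=\pa_t-\e\Delta+u\cdot\nabla,\qquad \psi(v):=\la v\ra/W(v),\qquad G:=\psi^{-1}\nabla_vf .
\]
Since $\psi$ is a Schwartz function, the moments $\int\psi g\,dv$ and $\int v\psi g\,dv$ are bounded in $H^{1/2}$ by $C\|g\|_Y$. The same is true with $W^{-1}$ in place of $\psi$.

We begin with constant coefficients. Given $x_*\in\T^3$, a subscript $*$ denotes the value of a coefficient for the state $Z_0$ at $x_*$, and $\sD_*=\pa_t-\e\Delta+u_*\cdot\nabla$.

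\begin{lemma}\label{L:frozen}
Suppose that $(q,y)\in L^2_TH^{1/2}$ solves
\begin{equation}\label{frozen}
\sD_*q+a_*|\nabla|y+b_*\intr\psi\,(v-u_*)\cdot\nabla h[G_*,q]\,dv=\Sigma_1,\qquad \sD_*y-\rho_*^{-1}|\nabla|q=\Sigma_2 .
\end{equation}
Then, with $C$ independent of $x_*$,
\[
\||\nabla|^{1/2}(q,y)\|_{L^2_TL^2}\le C\big(\|(q,y)(0)\|+\|\Sigma\|_{L^2_TH^{-1/2}+L^1_TL^2}\big).
\]
\end{lemma}

\begin{proof}
For each $\xi\ne0$, \eqref{frozen} is a linear integro-differential system in $t$ with a bounded convolution kernel. Its solution is $\mathcal G(t)(\hat q,\hat y)(0)+\mathcal G*\hat\Sigma$, where the fundamental matrix $\mathcal G$ grows at most exponentially. Let $\lambda$ be the Laplace variable, and define $z$ by
\begin{equation}\label{zdef}
\lambda+\e|\xi|^2+iu_*\cdot\xi=-i|\xi|z .
\end{equation}
Then $\im z>0$ when $\re\lambda>0$. With a tilde for the Fourier--Laplace transform in $(t,x)$,
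\[
\psi\tilde h=\frac{\omega\cdot\nabla_vf_*}{\omega\cdot(v-u_*)-z}\,\tilde q,\qquad \intr i\xi\cdot(v-u_*)\psi\tilde h\,dv=i|\xi|zI\tilde q ,
\]
where we used $\int\nabla_vf_*\,dv=0$. Thus, for large $\re\lambda$, the Laplace transform of $\mathcal G$ is $|\xi|^{-1}\mathbb A^{-1}$, with
\[
\mathbb A=\begin{pmatrix}-iz(1-b_*I)&a_*\\-\rho_*^{-1}&-iz\end{pmatrix},\qquad \det\mathbb A=\mP(x_*,\omega,z).
\]
By Lemma \ref{L:I}, $\mathbb A=-iz\,{\rm Id}+O(1)$. Together with \eqref{P} and compactness, this gives $|\mathbb A^{-1}|\le C\la z\ra^{-1}$ for $\im z\ge0$, uniformly in $(x_*,\omega)$. By the Paley--Wiener and Plancherel theorems, $\|\mathcal G\|_{L^2(0,\infty)}\le C|\xi|^{-1/2}$, and convolution with $\mathcal G$ has norm at most $C|\xi|^{-1}$ on $L^2(0,\infty)$. We use the first bound for the initial value and the $L^1_TL^2$ part of $\Sigma$, and the second for the remaining part. Summation in $\xi$ finishes the proof.
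\end{proof}

Given a path $Z=(f,p,u,s)$ in $\mathfrak B$, which need not solve any equation, consider the following system for $(g,q,w,\sigma)$:
\begin{equation}\label{lin}
\begin{aligned}
&\mt g+k\kappa\la v\ra^kg=W\nabla_vf\cdot\nabla q+r,\\
&\sD_\e q+a\nabla\cdot w+b\intr W^{-1}(v-u)\cdot\nabla g\,dv=r_1,\\
&\sD_\e w+\rho^{-1}\nabla q=r_2,\qquad \sD_\e\sigma=r_3 .
\end{aligned}
\end{equation}
With $y:=\Lambda^{-1}\nabla\cdot w$, we define
\begin{gather*}
\Theta:=\|(q,y)\|_{L^2_TH^{1/2}},\qquad \mn:=\|g\|_X+\|(q,w,\sigma)\|_{L^\infty_TL^2}+\sqrt\e\,\|\nabla(q,w)\|_{L^2_TL^2}+\Theta,\\
\mn_0:=\|(g,q,w,\sigma)(0)\|,\qquad \mr:=\|r\|_{L^2_TL^2_{(-1/2)}}+\|(r_1,r_2,r_3)\|_{L^2_TL^2}.
\end{gather*}

\begin{proposition}\label{P:lin}
There are $\delta\in(0,\delta_0]$, $T_0\in(0,1]$, and $C>0$, depending only on $Z_0$, with the following property. Let $T\le T_0$, and let $Z\in C([0,T];\mh^6)$ satisfy $\sup_t\|Z(t)-Z_0\|_{\mh^6}\le\delta$. Then every solution of \eqref{lin} with $g\in X$ and $(q,w,\sigma)\in C([0,T];L^2)\cap L^2_TH^1$ satisfies
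\[
\mn\le C\big(\mn_0+T^{\vartheta/2}\mr\big).
\]
\end{proposition}

\begin{proof}
We write $\me:=T^{\vartheta/2}(\mn+\mr)$ and proceed in three steps.

\medskip
\noindent$\bullet$ (Step A: Energy estimates) By Lemmas \ref{L:kin} and \ref{L:com}, $\|g\|_X\le C(\mn_0+\Theta+\me)$. We test the other equations with $q$, $w$, and $\sigma$. We have $\nabla\cdot w=\Lambda y$ and
\[
\la\rho^{-1}\nabla q,w\ra=-\la q,\rho^{-1}\Lambda y+w\cdot\nabla\rho^{-1}\ra .
\]
Since $\Lambda-|\nabla|$ is bounded on $L^2$, Lemma \ref{L:com} gives
\[
\|(q,w,\sigma)\|_{L^\infty_TL^2}^2+\e\|\nabla(q,w)\|_{L^2_TL^2}^2\le C\big(\mn_0^2+\Theta^2+\Theta\|g\|_{L^2_TY}+T^{1/2}\mn(\mn+\mr)\big).
\]
Therefore
\begin{equation}\label{stepA}
\mn\le C(\mn_0+\Theta+\me).
\end{equation}

It remains to bound $\Theta$. With $R_j=\Lambda^{-1}\pa_{x_j}$, we have
\[
R_j(\beta\pa_{x_l}h)-\beta\pa_{x_l}R_jh=[R_j\pa_{x_l},\beta]h-R_j(h\pa_{x_l}\beta),
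\]
which is bounded in $L^2$ by $C\|\beta\|_{H^3}\|h\|$. Applying $\Lambda^{-1}\nabla\cdot$ to the equation for $w$, we obtain
\begin{equation}\label{qy}
\sD_\e q+a|\nabla|y+b\intr W^{-1}(v-u)\cdot\nabla g\,dv=r_1',\qquad \sD_\e y-\rho^{-1}|\nabla|q=r_2',
\end{equation}
where $\|(r_1',r_2')\|\le C\|(q,w,r_1,r_2)\|$.

\medskip
\noindent$\bullet$ (Step B: Localization of the kinetic equation) Let $\gamma\in(0,1)$. The coefficients $\beta\in\{u,a,b,bu,\rho^{-1},G\}$ are bounded in $H^3_x$, where $G$ takes values in $H^2_v$. We choose $\delta$ and $R$ so small that, for every $x_*$,
\[
|\beta(t,x)-\beta_*|\le\gamma\qquad\text{whenever }|x-x_*|\le2R .
\]
Take a finite smooth partition of unity by functions $0\le\phi\le1$, each supported in some ball $B(x_*,R)$. We apply Lemma \ref{L:com}(ii) with a function $0\le\tilde\phi\le1$ supported in $B(x_*,2R)$. Until $\gamma$ is fixed, $C$ is independent of $\gamma$ and of the partition, while $C_\gamma$ may depend on both.

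Fix $\phi$, and set
\[
\Theta_\phi:=\|\phi(q,y)\|_{L^2_TH^{1/2}},\qquad g_\phi:=\la v\ra^{-1}\phi g,\qquad h:=h[G_*,\phi q].
\]
Then $\Theta_\phi+\|g_\phi\|_X\le C_\gamma\mn$ and $\mt g_\phi=G_*\cdot\nabla(\phi q)+S+r_\phi$, where
\begin{align*}
S&=\phi G\cdot\nabla q-G_*\cdot\nabla(\phi q),\\
r_\phi&=\la v\ra^{-1}\big(\phi r-k\kappa\la v\ra^k\phi g+(v\cdot\nabla\phi-\e\Delta\phi)g-2\e\nabla\phi\cdot\nabla g\big)+\phi g\,F\cdot\nabla_v\la v\ra^{-1}.
\end{align*}
Lemma \ref{L:com} and the definition of $\mn$ give
\[
\|S\|_{L^2_TY'}\le C\gamma\Theta_\phi+C_\gamma T^{1/2}\mn,\qquad \|r_\phi\|_{L^2_TL^2_{(-1/2)}}\le C_\gamma(\mn+\mr).
\]
By Lemma \ref{L:comp},
\begin{equation}\label{stepB}
\|g_\phi-h\|_{L^2_TY}\le C\mn_0+C\gamma\Theta_\phi+C_\gamma\me,\qquad \|h\|_{L^2_TY}\le C\Theta_\phi .
\end{equation}

\medskip
\noindent$\bullet$ (Step C: Localization of the acoustic equations) We multiply \eqref{qy} by $\phi$ and freeze each coefficient by Lemma \ref{L:com}(ii). In the integral we use $W^{-1}\phi g=\psi g_\phi$ and then replace $g_\phi$ by $h$. It follows that $\phi(q,y)$ solves \eqref{frozen} with $\Sigma=\Sigma'+\Sigma''$, where
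\[
\|\Sigma'\|_{L^2_TH^{-1/2}}\le C\gamma\big(\Theta_\phi+\|g_\phi\|_{L^2_TY}\big)+C\|g_\phi-h\|_{L^2_TY}+C_\gamma T^{1/2}\mn .
\]
The other part is $\Sigma''=\phi(r_1',r_2')-\e[\Delta,\phi](q,y)$, and $\|\Sigma''\|_{L^1_TL^2}\le C_\gamma T^{1/2}(\mn+\mr)$. Lemma \ref{L:frozen}, \eqref{stepB}, and $\|(q,y)\|_{L^2_TL^2}\le T^{1/2}\mn$ now yield
\[
\Theta_\phi\le C\mn_0+C\gamma\Theta_\phi+C_\gamma\me .
\]
We fix $\gamma$ with $C\gamma\le\frac12$. This fixes $\delta$ and the partition. Summing over $\phi$ gives $\Theta\le C(\mn_0+\me)$, and then \eqref{stepA} gives $\mn\le C\mn_0+CT^{\vartheta/2}(\mn+\mr)$. The claim follows for small $T_0$.
\end{proof}

\section{Approximations \& uniform bound estimates}\label{sec:4}

We first write \eqref{main_sys} in terms of $(f,p,u,s)$. Integrating the kinetic equation in $v$ gives $\sD_0\alpha=\int(v-u)\cdot\nabla f\,dv$. By the mass equation and the relation for $d\mathfrak e$, the left side of the energy equation equals $\alpha\rho\theta\,\sD_0s$. Hence, for regular solutions, \eqref{main_sys} is equivalent to the case $\e=0$ of
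\begin{equation}\label{app}
\begin{aligned}
&\mt f=3\kappa f+Q(f,f),\\
&\sD_\e p+a\nabla\cdot u+b\intr(v-u)\cdot\nabla f\,dv=-c^2(\pa_s\rho)\,\Phi,\\
&\sD_\e u+\rho^{-1}\nabla p=\frac\kappa{\alpha\rho}\intr(v-u)f\,dv,\\
&\sD_\e s=\Phi:=\frac\kappa{\alpha\rho\theta}\intr|v-u|^2f\,dv .
\end{aligned}
\end{equation}

\subsection{Approximate solutions}
We use \eqref{app} with $\e>0$ as an approximation. All unknowns receive the same diffusion in $x$. As \eqref{zdef} shows, this only shifts the Laplace variable, so no stronger condition than \eqref{P} is needed.

The next lemma gives the differentiated kinetic equation. We state it in a form that also covers the linear problem used to construct solutions.

\begin{lemma}\label{L:diff}
Let $\bar Z$ take values in $\mathfrak B$, with $\|\bar Z\|_{L^\infty_T\mh^m}\le M$ and $\md(\bar f)\in L^2_T$. Let $\bar\mt$ be the associated operator. Suppose that $f\in L^\infty_TH^m_k$ satisfies $\md(f)\in L^2_T$ and
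\begin{equation}\label{linkin}
\bar\mt f=3\bar\kappa f+Q^+(\bar f,\bar f)-Q^-(f,\bar f).
\end{equation}
Then, for $|\pa|\le m$, the function $g=W\pa f$ solves
\[
\bar\mt g+k\bar\kappa\la v\ra^kg=W\nabla_vf\cdot\nabla\pa\bar p+r,\qquad \|r\|_{(-1/2)}\le C_M\big(\md(f)+(1+\|f\|_{H^m_k})\md(\bar f)\big).
\]
Here $\pa\bar p=0$ if $\pa$ contains a derivative in $v$.
\end{lemma}

\begin{proof}
Conjugation by the weight gives
\begin{equation}\label{conj}
W\bar\mt(W^{-1}g)=\bar\mt g+k\bar\kappa\la v\ra^kg-k\la v\ra^{k-2}(\bar\kappa+\bar E\cdot v)g .
\end{equation}
The last term is bounded in $L^2_{(-1/2)}$ by $C\|g\|_{(1/2)}$. We apply $\pa$ to \eqref{linkin} and set aside $\nabla_vf\cdot\nabla\pa\bar p$; if $|\pa|=0$, we add and subtract this term. The commutator $[\pa,v\cdot\nabla]f$ is a sum of derivatives of $f$ of order $|\pa|$.

Each remaining term from the force is a derivative of $\bar p$, $\bar\kappa$, or $\bar\kappa\bar u$, times a derivative of $f$, times at most one power of $v$. Both orders are at most $m$, and their sum is at most $m+2$. So one of them is at most $m-2$, and we estimate that factor by $H^2_x\subset L^\infty_x$. After multiplication by $W$, the term is bounded in $L^2_{(-1/2)}$ by $C_M\md(f)$. The collision terms are estimated in the same way, using the Leibniz rule and Lemma \ref{L:Q}.
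\end{proof}

\begin{lemma}\label{L:exist}
For $\e\in(0,1]$ and $M>0$ there is $T_\e=T_\e(M)>0$ with the following property. If $\Zin$ is admissible, $\|\Zin\|_{\mh^m}\le M$, and $\|\Zin-Z_0\|_{\mh^6}\le\delta_0$, then \eqref{app} has a solution $Z\in C([0,T_\e];\mh^m)$ with values in $\mathfrak B$ such that
\[
Z(0)=\Zin,\qquad f\ge0,\qquad \md(f)\in L^2(0,T_\e),\qquad U\in L^2(0,T_\e;H^{m+1}).
\]
\end{lemma}

The proof is a fixed point argument, given in Appendix \ref{app:B}.

\subsection{Uniform bounds}
Let $\delta$ be as in Proposition \ref{P:lin}, and set
\[
\mathfrak X(T):=\sum_{|\pa|\le m}\|W\pa f\|_X+\|U\|_{L^\infty_TH^m}+\|p\|_{L^2_TH^{m+1/2}}+\|\nabla\cdot u\|_{L^2_TH^{m-1/2}} .
\]

\begin{proposition}\label{P:unif}
There are $T^*,M>0$ such that, for every $\e\in(0,1]$ and every admissible $\Zin$ with $\|\Zin-Z_0\|_{\mh^m}<\delta/4$, the system \eqref{app} has a solution on $[0,T^*]$ with $Z(0)=\Zin$, $f\ge0$, and
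\begin{equation}\label{unif}
\mathfrak X(T^*)\le\frac M2,\qquad \sup_{t\le T^*}\|Z(t)-Z_0\|_{\mh^6}\le\frac\delta2,\qquad \|\pa_tZ\|_{L^\infty_{T^*}L^2}\le C_M .
\end{equation}
\end{proposition}

\begin{proof}
Consider a solution with the regularity of Lemma \ref{L:exist} on $[0,T]$, $T\le T_0$, such that
\begin{equation}\label{boot}
\sup_{t\le T}\|Z(t)\|_{\mh^m}\le M,\qquad \sup_{t\le T}\|Z(t)-Z_0\|_{\mh^6}\le\delta .
\end{equation}
By Lemma \ref{L:diff} with $\bar Z=Z$ and Lemma \ref{L:kin}, $\mathfrak X(T)$ is finite.

Let $|\pa|\le m$. If $\pa$ acts only on $x$, then $(W\pa f,\pa p,\pa u,\pa s)$ solves \eqref{lin}. The remainders $r_1,r_2,r_3$ consist of derivatives of the right sides of \eqref{app} and of commutators $[\pa,\beta]\nabla h$. Here $\beta$ is a coefficient, and $h$ is a component of $U$ or a moment of $f$. All these functions are bounded in $H^m$, so $\|r_i\|\le C_M$. With Lemma \ref{L:diff}, we get $\mr\le C_M(1+\mathfrak X(T))$, and we apply Proposition \ref{P:lin}. If $\pa$ contains a derivative in $v$, we apply Lemmas \ref{L:diff} and \ref{L:kin} with $S=0$. Summing over $\pa$ gives
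\[
\mathfrak X(T)\le C_1\|\Zin\|_{\mh^m}+C_MT^{\vartheta/2}\big(1+\mathfrak X(T)\big),
\]
where $C_1\ge1$ does not depend on $M$.

We take $M=4C_1(\|Z_0\|_{\mh^m}+1)+2$, and $T^*\le T_0$ with $C_M(T^*)^{\vartheta/2}\le\frac12$. Then $\mathfrak X(T)\le M/2$ if $T\le T^*$. The equations and Lemma \ref{L:Q} give $\|\pa_tZ\|\le C_M$. After reducing $T^*$, Lemma \ref{L:hardy} gives $\|Z(t)-\Zin\|_{\mh^6}\le\delta/4$. Thus both bounds in \eqref{boot} improve by a factor of two. By continuity in time, repeated use of Lemma \ref{L:exist} extends the solution to $[0,T^*]$ with the bounds \eqref{unif}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{sec:5}

\subsection{Estimates for differences}
The following lemma does not use \eqref{P}.

\begin{lemma}\label{L:cauchy}
Let $Z,Z'$ be regular solutions, bounded by $M$ in $\mh^m$, for which $(p,s,\alpha)$ and $(p',s',\alpha')$ stay in a compact set $\mathcal K\subset\mathcal O\times(0,\infty)$. Put $(q,w,\sigma)=U-U'$ and $g=W(f-f')$, and let $\mt$ be the operator associated with $U$ and $\e=0$. Then
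\begin{equation}\label{diff}
\mt(f-f')=\nabla_vf'\cdot\nabla q+r_0,
\end{equation}
and $(g,q,w,\sigma)$ solves \eqref{lin} with the coefficients of the state $(f',U)$. The remainders satisfy
\begin{align*}
\|(r_0,r_1,r_2,r_3)\|&\le C\|Z-Z'\|_{\mh^0},\\
\|r\|_{(-1/2)}&\le C\|g\|_{(1/2)}+C\big(\md(f)+\md(f')\big)\|Z-Z'\|_{\mh^0},
\end{align*}
with $C=C(M,\mathcal K)$.
\end{lemma}

\begin{proof}
Subtracting the kinetic equations gives \eqref{diff} with
\[
r_0=-\big(\kappa u-\kappa'u'-(\kappa-\kappa')v\big)\cdot\nabla_vf'+3(\kappa f-\kappa'f')+Q(f-f',f)+Q(f',f-f').
\]
In each product we place the difference in $L^2_x$ and the other factor in $L^\infty_x$. Lemma \ref{L:Q} and \eqref{conj} then give the bounds on $r_0$ and $r$. In the fluid equations, each remainder is a sum of differences of smooth functions of $U$ and of the moments of $f$, multiplied by bounded functions. These are bounded in $L^2$ by $C\|Z-Z'\|_{\mh^0}$.
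\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We take $\delta_*=\delta/4$.

\medskip
\noindent$\bullet$ (Existence): By Lemma \ref{L:hardy}, the solutions from Proposition \ref{P:unif} converge in $C([0,T^*];\mh^{m-1})$ along a sequence $\e\to0$. The limit $Z$ solves \eqref{app} with $\e=0$, and $f\ge0$. It satisfies \eqref{unif} by weak lower semicontinuity. This includes the stated regularity of $p$ and $\nabla\cdot u$.

\medskip
\noindent$\bullet$ (Continuity in time): Let $|\pa|\le m$. Since $\pa p\in L^2_TH^{1/2}$, we have $W\nabla_vf\cdot\nabla\pa p\in L^2_TY'$. Lemmas \ref{L:diff} and \ref{L:kin} then give $W\pa f\in C([0,T^*];L^2)$.

The functions $q=\pa p$ and $y=\Lambda^{-1}\nabla\cdot\pa u$ belong to $L^2_TH^{1/2}$. By \eqref{qy}, their time derivatives belong to $L^2_TH^{-1/2}$. So they are continuous in $L^2$. Finally, $\sD_0s\in L^\infty_TH^m$, and $\sD_0(\nabla\times u)\in L^\infty_TH^{m-1}$ because $\nabla\times(\rho^{-1}\nabla p)=\nabla\rho^{-1}\times\nabla p$. The theory of linear transport equations with velocity in $L^\infty_TH^m$ shows that $s$ is continuous in $H^m$ and $\nabla\times u$ is continuous in $H^{m-1}$. Hence $Z\in C([0,T^*];\mh^m)$, and $Z$ is a regular solution.

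\medskip
\noindent$\bullet$ (Stability and uniqueness): Let $Z,Z'$ be two of the solutions just constructed. By \eqref{unif}, the state $(f',U)$ stays within $\delta$ of $Z_0$ in $\mh^6$. Lemma \ref{L:cauchy} gives $\mr\le C_M\mn$. By Proposition \ref{P:lin},
\[
\mn\le C\|Z(0)-Z'(0)\|_{\mh^0}+C_MT^{\vartheta/2}\mn .
\]
After a last reduction of $T^*$, this proves Definition \ref{D1}(ii).

Now let $Z'$ be any regular solution with $Z'(0)=Z(0)$, and let $[0,t_0]$ be the maximal interval on which $Z'=Z$. If $t_0<T^*$, then by continuity $(f',U)$ stays within $\delta$ of $Z_0$ for a short time after $t_0$. The same estimate, started at $t_0$ and with a constant depending on $Z'$, gives $Z'=Z$ slightly beyond $t_0$. Hence $t_0=T^*$. \qed

\section{Proofs of Theorem \ref{T2} and Corollary \ref{C1}}\label{sec:6}

\subsection{Proof of Theorem \ref{T2}}
Assume that the system is well-posed near $Z_0$, with constants $\delta_*,T,M,C$.

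\medskip
\noindent$\bullet$ (Step A: Zeros with $\im z>0$) Let $\Zin$ be any admissible state with $\|\Zin-Z_0\|_{\mh^m}<\delta_*$. We show that its function $\mP$ has no zero with $\im z>0$. Fix $x_*\in\T^3$ and a nonzero $\zeta\in C_c^\infty(\R^3)$. In this step, a subscript $*$ refers to $\Zin$ at $x_*$.

For large $N$, add $N^{-m}\zeta(N(x-x_*))$ to the pressure of $\Zin$. This perturbation is $O(N^{-3/2})$ in $H^m$. Let $Z^N$ be the resulting solution, and let $Z$ be the solution starting from $\Zin$. By Definition \ref{D1} and \eqref{ehrling}, $Z^N\to Z$ in $C([0,T];\mh^{m-1})$. Thus Lemma \ref{L:cauchy} applies to $(Z^N,Z)$ with a constant independent of $N$. Define
\[
(\varphi_N,q_N,w_N,\sigma_N)(t,x,v):=N^m(Z^N-Z)\Big(\frac tN,x_*+\frac xN,v\Big),\qquad t\le NT,\quad x\in(-\pi N,\pi N)^3 .
\]
By Definition \ref{D1}(ii), $\|(W\varphi_N,q_N,w_N,\sigma_N)(t)\|\le C\|\zeta\|$ for all $t\le NT$. A subsequence converges weakly, locally in $(t,x)$, to a limit with $(W\varphi,q,w)\in L^\infty(0,\infty;L^2)$ on $\R^3_x$.

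In the rescaled equations, $F\cdot\nabla_v\varphi_N$ and the remainders $r_0,\dots,r_3$ carry a factor $1/N$. They tend to zero in distributions. The other coefficients converge locally uniformly to their frozen values, and their $x$-derivatives tend to zero. Passing to the limit in the weak formulation gives
\begin{gather*}
(\pa_t+v\cdot\nabla)\varphi=\nabla_vf_*\cdot\nabla q,\qquad (\pa_t+u_*\cdot\nabla)w+\rho_*^{-1}\nabla q=0,\\
(\pa_t+u_*\cdot\nabla)q+a_*\nabla\cdot w+b_*\intr(v-u_*)\cdot\nabla\varphi\,dv=0,
\end{gather*}
with $(\varphi,q,w)(0)=(0,\zeta,0)$.

The limit is bounded in $L^2$ for all time. By Fubini's theorem, for almost every $\xi\in\R^3$ its Fourier--Laplace transform is holomorphic in the whole half-plane $\re\lambda>0$. With $z$ given by \eqref{zdef} for $\e=0$, the computation in Lemma \ref{L:frozen} gives $\tilde w=\omega\tilde q/(\rho_*z)$ and
\[
i|\xi|\,\mP(x_*,\omega,z)\,\tilde q(\lambda,\xi)=z\,\hat\zeta(\xi).
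\]
Since $\hat\zeta$ is real analytic, it is nonzero almost everywhere. Hence, for almost every $\omega$, the function $\mP(x_*,\omega,\cdot)$ has no zero in $\im z>0$. By Lemma \ref{L:I} and Hurwitz's theorem, this holds for every $\omega$.

\medskip
\noindent$\bullet$ (Step B: Real zeros) Suppose that $\mP(x_*,\omega,z_0)=0$ for the state $Z_0$, with $z_0\in\R$. Then $z_0\ne0$, because $\mP=c^2$ at $z=0$. All coefficients are now evaluated at $x_*$. If we add a nonnegative function $\varphi\in C_c^\infty(\R^3_v)$ to $f_0$, then $\alpha\mP$ changes by
\[
L_z(\varphi)=(z^2-c^2)\int_\R\bar\varphi\,d\tau+\rho c^2z^2\int_\R\frac{\bar\varphi'(\tau)}{\tau-z}\,d\tau ,
\]
where $\bar\varphi$ is the marginal of $\varphi$ in the variable $\tau=\omega\cdot(v-u)$. Every nonnegative function in $C_c^\infty(\R)$ is such a marginal. For $\bar\varphi(\tau)=\ell\,\zeta((\tau-z_0)/\ell)$ with $0\le\zeta\in C_c^\infty(\R)$, Plemelj's formula gives
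\[
\lim_{\ell\to0}L_{z_0}(\varphi)=\rho c^2z_0^2\Big({\rm p.v.}\int_\R\frac{\zeta'(\tau)}\tau\,d\tau+i\pi\zeta'(0)\Big).
\]
This number is positive if $\zeta\ne0$ vanishes near $0$. It is negative if $\zeta\ne0$ is even and nonincreasing in $|\tau|$. Its imaginary part can have either sign. Hence there are $\varphi_1,\dots,\varphi_4\ge0$ such that the convex hull of the points $L_z(\varphi_j)$ contains a fixed disc centered at $0$, for all $z$ near $z_0$ with $\im z\ge0$.

Take $z=z_0+i\gamma$. As $\gamma\downarrow0$ we have $\mP(x_*,\omega,z)\to0$. So we can write $-\alpha\mP(x_*,\omega,z)=\sum_jt_jL_z(\varphi_j)$ with $t_j\ge0$ and $t_j\to0$. For small $\gamma$, the state $(f_0+\sum_jt_j\varphi_j,U_0)$ is admissible and lies within $\delta_*$ of $Z_0$. Its function $\mP$ vanishes at $(x_*,\omega,z)$. This contradicts Step A. Together with Step A for $\Zin=Z_0$, this proves \eqref{P}. \qed

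\subsection{Proof of Corollary \ref{C1}}
By the two theorems, it suffices to show that \eqref{P} is equivalent to \eqref{slip}. Fix $x$, and put $d=\omega\cdot(V-u)$. The marginal of $f_0$ in $\tau=\omega\cdot(v-V)$ has derivative $-2\pi\tau\Psi(\tau^2)$. Therefore
\[
\mP=\mP_d(z):=c^2-z^2+bz^2I_0(z-d),\qquad I_0(z):=-2\pi\int_\R\frac{\tau\Psi(\tau^2)}{\tau-z}\,d\tau .
\]
For real $z$ we have $\im I_0(z)=-2\pi^2z\Psi(z^2)$. Since $\mP_d(0)\ne0$, the only possible real zero of $\mP_d$ is $z=d$. Moreover,
\[
\mP_d(d)=c^2-d^2(1+bJ),\qquad J:=-I_0(0)=\intr\frac{f_0}{|v-V|^2}\,dv .
\]
So a real zero exists exactly when $|d|=d_c:=c(1+bJ)^{-1/2}$. Condition \eqref{slip} says that $|V-u|<d_c$. If it fails, then $d=d_c$ for some $\omega$, and \eqref{P} fails.

For $|d|<d_c$ there is no real zero, and by Lemma \ref{L:I} the zeros stay in a bounded set. By the argument principle, the number of zeros in $\im z>0$ does not depend on $d\in(-d_c,d_c)$. For $d=0$ and $\im z>0$,
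\[
\frac{\mP_0(z)}z=\frac{c^2}z-z-2\pi b\int_\R\frac{\tau^2\Psi(\tau^2)}{\tau-z}\,d\tau ,
\]
and each of the three terms has negative imaginary part. So that number is zero, and \eqref{slip} implies \eqref{P}. The value of $J$ for a Maxwellian is a Gaussian integral. \qed

\appendix

\section{Proof of Lemma \ref{L:Q}}\label{app:A}

For the loss term, the first estimate follows from $|Q^-(f,g)|\le C\la v\ra|f|\,\|Wg\|$.

For the gain term, let $A$ and $B$ be the larger and the smaller of $\la v\ra$ and $\la v_*\ra$. A collision does not increase the kinetic energy, so
\[
\la v'\ra^k\le(A^2+B^2)^{k/2}\le A^k+\tfrac k2B^k .
\]
If $\la v'\ra\le A/2$, we even have $\la v'\ra^k\le A^k/2$. Treating this case and its complement separately, we obtain
\[
|v-v_*|\frac{W(v')}{W(v)W(v_*)}\le CA^{1/2}\la v'\ra^{1/2}e^{-(1-k/2)B^k}.
\]
Given a test function $\varphi$, set $\varphi_1=\la v\ra^{1/2}|\varphi|$, $z=v-v_*$, and $\tau=\omega\cdot z/|z|$. Then
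\begin{equation}\label{Qplus}
\Big|\intr WQ^+(f,g)\varphi\,dv\Big|\le C\iint A^{1/2}e^{-(1-k/2)B^k}|Wf|(v)\,|Wg|(v_*)\,\Pi(v,v_*)\,dvdv_*,
\end{equation}
where $\Pi(v,v_*)=\int_{\Sp^2}|\tau|\varphi_1(v')\,d\omega$.

For fixed $\tau$, the vectors $v'-v$ and $v'-v_*$ have lengths $l_1|z|$ and $l_2|z|$, where $l_1=\iota|\tau|$ and $l_2=(1-\iota(2-\iota)\tau^2)^{1/2}\ge(1-\tau^2)^{1/2}$. Their angles with $z$ depend only on $\tau$. Consider the average of $\varphi_1(v')$ over the circle of those $\omega$ with the given $\tau$. By Jensen's inequality and rotation invariance, its $L^2_z$ norm is at most $l_1^{-3/2}\|\varphi_1\|$ when $v$ is fixed, and at most $l_2^{-3/2}\|\varphi_1\|$ when $v_*$ is fixed. Since $\int_{-1}^1|\tau|(l_1^{-3/2}+l_2^{-3/2})\,d\tau<\infty$, we get
\[
\sup_v\|\Pi(v,\cdot)\|+\sup_{v_*}\|\Pi(\cdot,v_*)\|\le C\|\varphi\|_{(1/2)} .
\]
We split \eqref{Qplus} according to which velocity is larger. We apply the Cauchy--Schwarz inequality first in the larger velocity and then in the smaller one, where $e^{-(1-k/2)B^k}$ is square integrable because $k<2$. By duality, this proves the first estimate. The second follows from the first, used with an exponent $k'\in(1,k)$ in place of $k$. \qed

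\section{Proof of Lemma \ref{L:exist}}\label{app:B}

We choose $M'$ large and then $T$ small, both depending only on $\e$ and $M$. Let $\mathcal C$ be the set of $\bar Z\in C([0,T];\mh^{m-1})$ such that $\bar f\ge0$ and
\[
\sup_{t\le T}\|\bar Z(t)-\Zin\|_{\mh^{m-1}}\le\delta_0,\qquad \|\bar Z\|_{L^\infty_T\mh^m}+\|\md(\bar f)\|_{L^2_T}+\|\bar U\|_{L^2_TH^{m+1}}\le M' .
\]
This set is closed and convex. For small $T$ it contains the constant path obtained by truncating $f_{\rm in}$ at large velocities. The radius of truncation depends only on $M$, by the proof of Lemma \ref{L:hardy}. We define a map $\bar Z\mapsto Z$ on $\mathcal C$, with $Z(0)=\Zin$, as follows.

\medskip
\noindent$\bullet$ (Step A: The fluid part) The last three equations of \eqref{app} have the form $\pa_tU-\e\Delta U=\mathcal F(Z)$, and $\|\mathcal F(\bar Z)\|_{H^{m-1}}\le C_{M'}$ on $\mathcal C$. Let $U$ solve the heat equation with source $\mathcal F(\bar Z)$. Then $U\in C([0,T];H^m)$ and
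\[
\|U\|_{L^\infty_TH^m}+\|U\|_{L^2_TH^{m+1}}\le C_\e\big(M+C_{M'}T^{1/2}\big).
\]

\medskip
\noindent$\bullet$ (Step B: The kinetic part) We let $f$ solve the linear equation \eqref{linkin}. Suppose first that $\bar Z$ and $f_{\rm in}$ are smooth, with bounded velocity support. There is no diffusion in $v$, and $|\bar F|\le C\la v\ra$. Hence the Feynman--Kac formula gives a smooth solution with bounded velocity support. It is nonnegative because $Q^+(\bar f,\bar f)\ge0$ and $Q^-(\cdot,\bar f)$ is a multiplication operator.

We apply Lemmas \ref{L:diff} and \ref{L:kin} with $S=0$. The term $W\nabla_vf\cdot\nabla\pa\bar p$ can be included in $r$, since $\bar p$ is bounded in $L^2_TH^{m+1}$. This gives
\[
\sum_{|\pa|\le m}\|W\pa f\|_X\le CM+C_{M'}T^\vartheta\Big(1+\sum_{|\pa|\le m}\|W\pa f\|_X\Big),
\]
with $C$ independent of $M'$. For small $T$, the left side is at most $2CM+1$.

For general $\bar Z$ and $f_{\rm in}$, we truncate in $v$ and mollify. This preserves nonnegativity, keeps $\bar Z$ in $\mathfrak B$, and changes the bounds only by a fixed factor. A weak limit is a nonnegative solution of \eqref{linkin} with the same type of bound. It belongs to $C([0,T];H^m_k)$ by Lemma \ref{L:kin}. It is unique in this class for small $T$, by Lemma \ref{L:kin} applied to the weighted difference $g$ of two solutions, for which $\|r\|_{(-1/2)}\le C_{M'}\|g\|_{(1/2)}$.

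\medskip
\noindent$\bullet$ (Step C: The fixed point) By Steps A and B, $Z$ satisfies the second bound in the definition of $\mathcal C$ if $M'$ is large and $T$ is small. The equations give $\|\pa_tZ\|\le C_{M'}$. By Lemma \ref{L:hardy}, the first bound also holds for small $T$, and the image of $\mathcal C$ is relatively compact. This compactness and the uniqueness for the two linear problems imply that the map is continuous. Schauder's theorem gives a fixed point, which is the required solution. \qed

\end{document}
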